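\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ph}{\varphi}
\newcommand{\cd}[2]{\langle #1\mid #2\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Flexible rank-metric stability]{Flexible rank-metric stability of
amenable groups and higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that irreducible lattices in semisimple Lie groups of higher rank are
flexibly uniformly stable in the rank metric, over every field and with a linear
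estimate. This answers a question of Bachner. Amenable groups have the same
property with an absolute constant, which settles a problem of Kazhdan and
Ziegler on quasi-homomorphisms from $\ZZ$. We also show that flexibility is
necessary over every field, and that lattices of rank one are not flexibly
stable.
\end{abstract}
\maketitle

\section{Introduction}

Ulam's stability problem asks whether a map that nearly respects a group law
must lie near a homomorphism. The model for a positive answer is the following.

\begin{thm*}[Kazhdan \cite{Kaz}]
A map from an amenable group to a unitary group, multiplicative up to
$\delta\le1/200$ in the operator norm, is uniformly within $2\delta$ of a unitary
representation.
\end{thm*}

In finite dimensions, stability in the operator norm is also known for
$SL_m(\ZZ)$ with $m\geq3$ \cite{BOT} and for many other lattices of higher rank
\cite{GLMR}. It fails for nonabelian free groups \cite{Rol}.

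We measure errors by rank instead, as in \cite{AP,Bac}. Let $F$ be a field. A map
$\ph:\Gamma\to GL_n(F)$ is a \emph{$\delta$-representation} if
\[
\rank\bigl(\ph(\gamma\gamma')-\ph(\gamma)\ph(\gamma')\bigr)\le\delta n
\qquad\forall\gamma,\gamma'\in\Gamma .
\]
Its distance from $\psi:\Gamma\to GL_N(F)$ is
\[
d(\ph,\psi)=\sup_{\gamma\in\Gamma}
\frac{\rank(\ph(\gamma)-\psi(\gamma))}{\min(n,N)},
\]
where the smaller matrix is padded with zeros. The group is \emph{flexibly
$F$-stable} if for every $\varepsilon>0$ there is $\delta>0$ such that each
$\delta$-representation is within $\varepsilon$ of a representation. It is
\emph{strictly $F$-stable} if one can moreover take $N=n$.

Bachner \cite[Theorem 1.1]{Bac} showed that irreducible lattices of higher rank
are not strictly $\CC$-stable, and left open whether they are flexibly stable.
Our first main result says that they are.

\begin{thm}\label{thm:lattices}
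Let $G$ be a connected semisimple Lie group with finite center, no compact
factors and real rank at least $2$. There is a constant $C=C(G)$ with the
following property. For every irreducible lattice $\Gamma\le G$, every field $F$
and every $\delta$-representation $\ph:\Gamma\to GL_n(F)$, there is a
representation $\psi:\Gamma\to GL_N(F)$ with
\[
n\le N\le(1+C\delta)n\qquad\text{and}\qquad d(\ph,\psi)\le C\delta .
\]
\end{thm}

Cocompact lattices are included. The linear order is optimal, since a map within
$\varepsilon$ of a representation is an $O(\varepsilon)$-representation. Our
second main result is the rank-metric form of Kazhdan's theorem.

\begin{thm}\label{thm:amenable}
The same conclusion holds for every amenable group and every field, with an
absolute constant $C$.
\end{thm}

Stability was known for each finite group, with a constant depending on the group
\cite{MY}. The class of all finite groups and the group $\ZZ$ were both open
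\cite[Section 2.2]{Bac}. An additive version for $\ZZ$ was posed by Kazhdan and
Ziegler \cite{KZ}, who could not decide it for defect $2$ over $\CC$. It was
solved for diagonal matrices in \cite{DESTV}, and for symmetric matrices with
defect $1$ in \cite{STV}. We obtain the general case.

\begin{cor}\label{cor:KZ}
Let $L$ be a vector space over any field, and let
$A:\ZZ\to\operatorname{End}(L)$ satisfy $\rank(A(m+m')-A(m)-A(m'))\le r$ for all
$m,m'$. Then $\rank(A(m)-mA(1))\le Cr$ for all $m$, with $C$ absolute.
\end{cor}

Finally, we determine when flexibility can be dropped, and we show that the
assumption on the rank is needed.

\begin{thm}\label{thm:negative}
Let $F$ be any field.
\begin{enumerate}
\item A group is strictly $F$-stable if and only if it is flexibly $F$-stable and
its finite-dimensional irreducible representations over $F$ have bounded
dimension.
\item The lattices of Theorem \ref{thm:lattices} are not strictly $F$-stable.
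\item Acylindrically hyperbolic groups are not flexibly $F$-stable.
\end{enumerate}
\end{thm}

Lattices of rank one are acylindrically hyperbolic \cite{Osin}. So an irreducible
lattice in a connected semisimple group with finite center and no compact factors
is flexibly $F$-stable exactly when the rank is at least $2$, and it is never
strictly $F$-stable. By contrast, abelian groups are strictly stable over
algebraically closed fields. Part (2) extends \cite[Theorem 1.1]{Bac} to all
fields, and part (3) builds on the example for free groups in
\cite[Section 4]{Bac}.

\medskip

The closest positive results concern other metrics. Amenable groups are flexibly
stable in the Hilbert--Schmidt norm \cite{GH,DOT} and in permutations \cite{BC}.
Becker and Chapman \cite{BC} also treat $SL_m(\ZZ)$, using bounded generation.
For general lattices of higher rank, stability in permutations would follow from
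a conjecture on conjugacy width \cite{AM}. We do not address that question.

Our proof of Theorem \ref{thm:amenable} replaces averaging of operators by
minimization of submodular functions of subspaces, in the spirit of the
Harder--Narasimhan filtration. We carry it out for amenable actions, so that it
applies to the action of a lattice on $G/P$. The resulting bundles for the
different minimal parabolic subgroups $P$ are then glued into one representation.
The use of amenability of $P$ together with the Mautner phenomenon is borrowed
from superrigidity \cite{Zim} and from the work of Burger and Monod on bounded
cohomology \cite{BM}.

\section{Preliminaries and first observations}

\subsection{Subspaces and submodular functions}

For finite-dimensional subspaces $A,A'$ of a vector space, put
\[
\cd{A}{A'}=\dim\,(A+A')/A',\qquad \dist(A,A')=\cd{A}{A'}+\cd{A'}{A}.
\]
Then $\dist$ is a metric. A real function $f$ of subspaces is \emph{submodular}
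if $f(A+A')+f(A\cap A')\le f(A)+f(A')$. Examples are $\pm\dim A$, the function
$\dist(A,D)$ for fixed $D$, the function $\dim J(A)$ for a linear map $J$, and
sums and averages of these.

\begin{lem}\label{lem:min}
A bounded submodular function on the subspaces of a finite-dimensional space has
a minimizer that contains all other minimizers.
\end{lem}

\begin{proof}
Normalize $\inf f=0$. Let $m$ be the largest dimension in which the infimum is
$0$, and choose $\delta>0$ with $f\ge2\delta$ in all larger dimensions. If
$\dim A=m$ and $f(A),f(A')<\delta$, then $f(A+A')<2\delta$, so $A'\subseteq A$.
Hence exactly one $m$-dimensional subspace has $f<\delta$. It must have $f=0$,
and it contains every minimizer.
\end{proof}

\subsection{Amenable actions and iterated means}\label{sec:means}

Let $\Gamma$ act ergodically on a standard probability space $B$, preserving null
sets. Suppose that there is a positive, unital, $L^\infty(B)$-linear map
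\[
\EE:L^\infty(B\times\Gamma)\to L^\infty(B)
\]
that is equivariant for the action $\gamma(b,x)=(\gamma b,\gamma x)$. We work in
one of two settings:
\begin{enumerate}
\item[(i)] $B$ is a point, $\Gamma$ is amenable, and $F$ is arbitrary;
\item[(ii)] $\Gamma$ and $F$ are countable.
\end{enumerate}
Such an $\EE$ exists when $\Gamma$ is a lattice in $G$ and $B=G/H$ with $H$
closed and amenable \cite[4.3.7]{Zim}, \cite{AEG}.

In setting (ii), matrices, finite-dimensional subspaces and tuples of group
elements range over countable sets. We always choose the first admissible object
in a fixed enumeration, so our choices are measurable in $b$. The countably many
relations that we use hold off a single invariant null set. By
$L^\infty(B)$-linearity, a parameter that depends measurably on $b$ may be
substituted under $\EE$. We usually omit $b$ from the notation.

For a bounded function of several variables in $\Gamma$, put
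$\EE_{x_1,\dots,x_m}=\EE_{x_1}\cdots\EE_{x_m}$. \emph{The order of the variables
matters, and we never change it.} A variable on which the function does not
depend may be deleted.

Call an object \emph{invariant} if it is unchanged by
$(b,x_1,\dots,x_m)\mapsto(\gamma b,\gamma x_1,\dots,\gamma x_m)$. Averaging the
last variable preserves invariance. By ergodicity, the full mean of an invariant
function is a constant.

We also use Markov's inequality in the following form. If $f_1,f_2,f_3\ge0$ have
means at most $c_1,c_2,c_3>0$, then for almost every $b$ some tuple satisfies
$f_i\le4c_i$ for all $i$. This is because $\sum f_i/c_i$ has mean at most $3$.

\begin{lem}\label{lem:sample}
Let $P_x$, $x\in\Gamma$, be subspaces of a finite-dimensional space with
$\cd{P_x}{P_{x'}}\le t$ for all $x,x'$. They may depend on $b$ and on further
variables, each of which is averaged before or after all the $x_i$. Then
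\[
\EE\,\cd{P_{x_1}\cap\dots\cap P_{x_k}}{P_{x_{k+1}}+\dots+P_{x_{2k}}}
\le 2^{1-k}t .
\]
\end{lem}

\begin{proof}
Let $u(i,j)$ be the corresponding mean with $i$ intersected subspaces followed by
$j$ summed ones. It is nonincreasing in $i$ and in $j$. For any subspaces
$I,P,S$,
\[
\cd{I}{S}=\cd{I\cap P}{S}+\cd{I}{S+(I\cap P)}\ge\cd{I\cap P}{S}+\cd{I}{S+P}.
\]
Let $I$ be the intersection of the first $i$ subspaces, $P$ the next subspace,
and $S$ the sum of the following $j$. Taking means gives
\[
u(i,j)\ge u(i+1,j)+u(i,j+1)\ge2u(i+1,j+1).
\]
Finally, $u(1,1)\le t$.
\end{proof}

\subsection{Approximate cocycles}

An \emph{$r$-cocycle} consists of spaces $V(b)=F^{n(b)}$ of bounded dimension and
linear maps $\ph(\gamma,b):V(b)\to V(\gamma b)$, all measurable in $b$, such that
$\ph(e,b)=1$ and
\[
\rank\bigl(\ph(\gamma\gamma',b)-\ph(\gamma,\gamma'b)\ph(\gamma',b)\bigr)\le r .
\]
If $r<1$, this is an exact \emph{cocycle}. When $B$ is a point, a cocycle is a
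representation.

A \emph{$t$-comparison map} from $(V',\ph')$ to $(V,\ph)$ is a measurable family
of linear maps $\xi_b:V'(b)\to V(b)$, with kernel and cokernel of dimension at
most $t$, such that
\[
\rank\bigl(\xi_{\gamma b}\,\ph'(\gamma,b)-\ph(\gamma,b)\,\xi_b\bigr)\le t .
\]
Under composition of comparison maps, the parameters $t$ add.

\begin{lem}\label{lem:convert}
If there is a $t$-comparison map from a representation to
$\ph:\Gamma\to GL_n(F)$, then there is a representation $\psi$ of dimension
$N\in[n,n+t]$ with $d(\ph,\psi)\le3t/n$.
\end{lem}

\begin{proof}
Add a trivial representation on a complement of $\im\xi$, and extend $\xi$ by the
inclusion. Now $\xi$ is onto, its kernel has dimension at most $t$, and
$\rank(\xi\psi(\gamma)-\ph(\gamma)\xi)\le2t$. In a suitable basis $\xi$ is the
coordinate projection $F^N\to F^n$. The remaining $N-n$ rows of $\psi(\gamma)$
contribute rank at most $t$.
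\end{proof}

A $\delta$-representation satisfies $\rank(\ph(e)-1)\le\delta n$. After replacing
$\ph(e)$ by $1$, it becomes a $2\delta n$-cocycle that does not depend on $b$. To
prove Theorems \ref{thm:lattices} and \ref{thm:amenable}, it therefore suffices
to find, for each such $r$-cocycle, a $Cr$-comparison map from a representation.

\section{Amenable groups and amenable actions}

\begin{thm}\label{thm:cocycle}
There is an absolute constant $C_0$ such that, in either setting of Section
\ref{sec:means}, every $r$-cocycle admits a $C_0r$-comparison map from a cocycle.
\end{thm}

Setting (i) gives Theorem \ref{thm:amenable}. Theorem \ref{thm:cocycle} follows,
with $C_0=2C_1$, by applying the next proposition until the defect is less than
$1$.

\begin{prop}\label{prop:half}
There is an absolute constant $C_1$ such that, for $r\ge1$, every $r$-cocycle
admits a $C_1r$-comparison map from an $(r/2)$-cocycle.
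\end{prop}

The plan is to collect exact local sections of $\ph$ into a large
$\Gamma$-module, and to measure its subspaces by an invariant function $s$. We
find a subspace that is almost invariant as measured by $s$, and we divide it by
the part on which $s$ is small.

Throughout this section $k\ge2$ is an integer, to be fixed at the end, and
$\lambda=3/4$. We write $X\lesssim Y$ if $X\le k^CY$ for an absolute constant
$C$. Put $n=\dim V(b)$.

\subsection{Local sections}

For $x,y\in\Gamma$ define the invariant objects
\[
V_x=V(x^{-1}b),\qquad R_{x,y}=\ph(x^{-1}y,y^{-1}b):V_y\to V_x .
\]
Then $R_{x,x}=1$ and $\rank(R_{x,y}R_{y,z}-R_{x,z})\le r$. In particular the
kernel and cokernel of $R_{x,y}$ have dimension at most $r$, and
$|\dim V_x-n|\le r$.

For tuples $S,T$ in $\Gamma$, let $V_S=\bigoplus_{x\in S}V_x$, and let
$R_{S,T}:V_T\to V_S$ be the block matrix $(R_{x,y})$. We have
\begin{equation}\label{eq:blocks}
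\rank(R_{S,y}-R_{S,y'}R_{y',y})\le|S|r,\qquad
\rank(R_{x,T}-R_{x,x'}R_{x',T})\le|T|r,
\end{equation}
and hence
\begin{equation}\label{eq:near}
\cd{\im R_{S,y}}{\im R_{S,y'}}\le|S|r,\qquad
\cd{\ker R_{x',T}}{\ker R_{x,T}}\le|T|r .
\end{equation}
Define
\[
H(S,T)=\bigcap_{y\in T}\im R_{S,y}\subseteq V_S .
\]
Each coordinate projection $H(S,T)\to V_x$ has kernel of dimension at most $r$.
By \eqref{eq:near}, $\dim H(S,T)=n+O(|S||T|r)$.

A \emph{column system} consists of two pieces of data. The first is an integer
$\ell$ with $2k$ marked positions in $\{1,\dots,\ell\}$. For
$\sigma\in\Gamma^\ell$, let $S_\sigma$ be the first $k$ marked entries and
$T_\sigma$ the last $k$, and put $H(\sigma)=H(S_\sigma,T_\sigma)$. The second is
an invariant measurable family of subspaces $L(\sigma)\subseteq H(\sigma)$, called
\emph{columns}. The columns may depend on the unmarked entries as well.

Writing concatenation of tuples as juxtaposition, put
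\[
L(\sigma,\tau)=\{(v,w)\in H(S_\sigma S_\tau,T_\sigma T_\tau):
v\in L(\sigma),\ w\in L(\tau)\}.
\]
Let $L_1(\sigma,\tau)\subseteq L(\sigma)$ and $L_2(\sigma,\tau)\subseteq L(\tau)$
be the two projections of this space. Both projection maps have kernel of
dimension at most $r$.

\begin{lem}\label{lem:core}
There is a column system with $\EE_\sigma\dim H(\sigma)/L(\sigma)\lesssim r$ and
\[
\EE_{\alpha_1,\dots,\alpha_k,\sigma,\tau_1,\dots,\tau_k}
\Bigl\langle L(\sigma)\Bigm|
\sum_{i=1}^kL_2(\alpha_i,\sigma)+\sum_{i=1}^kL_1(\sigma,\tau_i)\Bigr\rangle
\lesssim\lambda^kr .
\]
\end{lem}

\begin{proof}
The quantity
\[
\Phi(L)=\EE_{\sigma,\tau}\dim L(\sigma,\tau)-\tfrac12\EE_\sigma\dim L(\sigma)
\]
is a real number, bounded uniformly over all column systems. Choose $L$ with
$\Phi(L)$ within $\lambda^kr$ of the supremum.

Comparing with the system $L=H$ gives $\Phi(L)\ge n/2-O(k^2r)$. On the other
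hand, $\Phi(L)\le\frac12\EE\dim L(\sigma)+r$. Hence
$\EE\dim L(\sigma)\ge n-O(k^2r)$, which is the first assertion. It also follows
that $\EE\dim L(\sigma,\tau)\ge n-O(k^2r)$.

For $\omega=(\alpha_1,\dots,\alpha_i,\sigma,\tau_1,\dots,\tau_j)$ put
\[
L'(\omega)=\sum_{a\le i}L_2(\alpha_a,\sigma)+\sum_{a\le j}L_1(\sigma,\tau_a),
\qquad u(i,j)=\EE_\omega\dim L(\sigma)/L'(\omega).
\]
The function $u$ is nonincreasing in $i$ and $j$, and $u(1,1)\lesssim r$ by the
previous paragraph. With the marked entries of $\sigma$ as its marked entries,
$L'$ is again a column system. If $\omega'$ has middle block $\sigma'$, then
\[
\dim L'(\omega,\omega')\ge\dim L(\sigma,\sigma')
-\cd{L_1(\sigma,\sigma')}{L'(\omega)}-\cd{L_2(\sigma,\sigma')}{L'(\omega')}.
\]
In $\EE_{\omega,\omega'}$, the block $\sigma'$ comes after all of $\omega$, and
$\sigma$ comes before all of $\omega'$. The two subtracted terms therefore have
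means $u(i,j)-u(i,j+1)$ and $u(i,j)-u(i+1,j)$. Thus
\[
\lambda^kr\ge\Phi(L')-\Phi(L)\ge\tfrac12u(i,j)-2\bigl(u(i,j)-u(i+1,j+1)\bigr).
\]
This says $u(i+1,j+1)\le\lambda u(i,j)+\frac12\lambda^kr$. Iterating, we get
$u(k,k)\lesssim\lambda^kr$.
\end{proof}

Fix such a system, and form the external direct sum
\[
\MM_b=\bigoplus_{\sigma\in\Gamma^\ell}L(\sigma).
\]
An element $\gamma$ maps $\MM_b$ onto $\MM_{\gamma b}$ by moving the summand
$\sigma$ to the summand $\gamma\sigma$. These maps compose exactly. Let
$\Delta(\sigma,\tau)\subseteq\MM_b$ consist of the differences $v-w$ with
$(v,w)\in L(\sigma,\tau)$, where $v$ is placed in the summand $\sigma$ and $w$ in
the summand $\tau$.

Define $\xi_b:\MM_b\to V_e=V(b)$ on $L(\sigma)$ by $\xi v=R_{e,x}v_x$, where $x$
is the first entry of $S_\sigma$. On each column, $\xi$ has kernel of dimension
at most $2r$. We have $\xi_{\gamma b}\gamma v=R_{\gamma^{-1},x}v_x$ and
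$\ph(\gamma,b)=R_{\gamma^{-1},e}$, so
\begin{equation}\label{eq:xi}
\rank\bigl(\xi_{\gamma b}\gamma-\ph(\gamma,b)\xi_b\bigr)\le r
\quad\text{on each column.}
\end{equation}

\subsection{Measuring subspaces}

\begin{lem}\label{lem:size}
There is a nonnegative, monotone, submodular function $s=s_b$ on the
finite-dimensional subspaces of $\MM_b$, with $s(0)=0$ and
$s_{\gamma b}(\gamma W)=s_b(W)$, such that:
\begin{enumerate}
\item $\EE_{\sigma,\tau}\,s(\Delta(\sigma,\tau))\lesssim2^{-k}r$;
\item $|s(W)-\dim\xi W|\lesssim r$ whenever $W$ lies in a sum of at most $6k$
columns.
\end{enumerate}
\end{lem}

\begin{proof}
For every matrix $R$ over $F$, fix a matrix $R^+$ with $RR^+R=R$. For
$X,Y\in\Gamma^k$ put $K_{X,Y}=\sum_{x\in X}\ker R_{x,Y}$. Define a linear map
\[
J_{X,Y}:\MM\to V_Y/K_{X,Y},\qquad
J_{X,Y}\,v=R_{S_\sigma,Y}^+v+K_{X,Y}\quad(v\in L(\sigma)),
\]
and put $s(W)=\EE_{X,Y}\dim J_{X,Y}W$. This function is nonnegative, monotone and
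submodular. It satisfies $s_{\gamma b}(\gamma W)=s_b(W)$ because $\EE$ is
equivariant.

(1) Suppose that $(v,w)\in L(\sigma,\tau)$ equals $R_{S_\sigma S_\tau,Y}\,z$ for
some $z\in V_Y$. Then $R^+_{S_\sigma,Y}v-z\in\ker R_{S_\sigma,Y}$, and similarly
for $w$. So $J_{X,Y}(v-w)$ lies in the image of
$\ker R_{S_\sigma,Y}+\ker R_{S_\tau,Y}$. Therefore
\begin{align*}
\dim J_{X,Y}\Delta(\sigma,\tau)\le{}&
\Bigl\langle\bigcap_{y\in T_\tau}\im R_{S_\sigma S_\tau,y}\Bigm|
\sum_{y\in Y}\im R_{S_\sigma S_\tau,y}\Bigr\rangle\\
&+\sum_{S\in\{S_\sigma,S_\tau\}}
\Bigl\langle\bigcap_{x\in S}\ker R_{x,Y}\Bigm|
\sum_{x\in X}\ker R_{x,Y}\Bigr\rangle .
\end{align*}
The variables are averaged in the order $S_\sigma,S_\tau,T_\tau,X,Y$. Lemma
\ref{lem:sample} and \eqref{eq:near} apply to each term, and bound the total mean
by $2^{1-k}\cdot4kr$.

(2) Fix $X,Y$ and put $D=R_{e,Y}K_{X,Y}$. By \eqref{eq:near}, $\dim D\le k^2r$,
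and the map $\mu:V_Y/K_{X,Y}\to V_e/D$ induced by $R_{e,Y}$ has kernel of
dimension at most $kr$.

The subspace $L(\sigma)\cap\im R_{S_\sigma,Y}$ has codimension at most $kr$ in
$L(\sigma)$, again by \eqref{eq:near}. For $v$ in this subspace and
$z=R^+_{S_\sigma,Y}v$, we have
\[
\xi v=R_{e,x}R_{x,Y}z,\qquad \mu J_{X,Y}v=R_{e,Y}z+D .
\]
By \eqref{eq:blocks}, the maps $\mu J_{X,Y}$ and $\xi\bmod D$ differ by rank at
most $2kr$ on each column. Hence $|\dim J_{X,Y}W-\dim\xi W|\lesssim r$ for all
$X,Y$.
\end{proof}

For a finite-dimensional $Z\subseteq\MM$ and $\theta\in[\frac14,\frac34]$, put
\[
\rho_\theta(Z)=\min_{K\subseteq Z}\bigl(\theta\dim Z/K+s(K)\bigr).
\]
Let $K_\theta(Z)$ be the largest minimizer, given by Lemma \ref{lem:min}. Put
$U_\theta(Z)=Z/K_\theta(Z)$ and $d_\theta(Z)=\dim U_\theta(Z)$. These
constructions commute with $\Gamma$.

\begin{lem}\label{lem:rho}
\leavevmode
\begin{enumerate}
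\item The function $\rho_\theta$ is nonnegative, monotone and submodular, and
$\rho_\theta\le\min(s,\dim)$.
\item Let $Z\subseteq Z'$, let $t=\rho_\theta(Z')-\rho_\theta(Z)$, and let
$0<h\le\frac34-\theta$. Then $K_\theta(Z)\subseteq K_\theta(Z')$ and
$d_{\theta+h}(Z)\le d_\theta(Z)$. The induced map $U_\theta(Z)\to U_\theta(Z')$
has cokernel of dimension at most $4t$, and kernel of dimension at most
\[
d_\theta(Z)-d_{\theta+h}(Z)+t/h+4t .
\]
\item Let $Z$ be a sum of at most $6k$ columns, and let $q:Z\to U_\theta(Z)$ be
the quotient map. Let $\xi_Z:U_\theta(Z)\to V_e$ be a linear section of $q$
followed by $\xi$. Then $\dim\ker\xi_Z\lesssim r$ and
$\rank(\xi_Zq-\xi|_Z)\lesssim r$. In particular,
$|d_\theta(Z)-\dim\xi Z|\lesssim r$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $K=K_\theta(Z)$ and $K'=K_\theta(Z')$.

(1) For monotonicity, test $\rho_\theta(Z)$ with $K'\cap Z$. For submodularity,
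test $\rho_\theta(Z+Z')$ with $K+K'$ and $\rho_\theta(Z\cap Z')$ with $K\cap K'$.
For the upper bounds, test with $Z$ and with $0$.

(2) The function $f=s-\theta\dim$ is submodular, and $f(K\cap K')\ge f(K)$. Hence
$f(K+K')\le f(K')$, and so $K\subseteq K'$. Let $c$ be the dimension of the
cokernel. Testing with $K'\cap Z$ gives
$\rho_\theta(Z)\le\rho_\theta(Z')-\theta c$, so $c\le4t$. Next,
\[
\rho_\theta(Z)+h\,d_{\theta+h}(Z)\le\rho_{\theta+h}(Z)\le\rho_{\theta+h}(Z')
\le\rho_\theta(Z')+h\,d_\theta(Z').
\]
Thus $d_\theta(Z')\ge d_{\theta+h}(Z)-t/h$. Taking $Z'=Z$ gives
$d_{\theta+h}(Z)\le d_\theta(Z)$. In general the kernel has dimension
$d_\theta(Z)-d_\theta(Z')+c$, and the stated bound follows.

(3) Let $K_0=Z\cap\ker\xi$. We have $f(K)\le f(K_0)$ and
$\dim K=\dim\xi K+\dim(K\cap K_0)$. With Lemma \ref{lem:size}(2), these give
\[
(1-\theta)\dim\xi K+\theta\cd{K_0}{K}\lesssim r .
\]
The image of $\xi_Zq-\xi|_Z$ lies in $\xi K$, and $\dim\ker\xi_Z\le\cd{K_0}{K}$.
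\end{proof}

\subsection{Halving the defect}

\begin{proof}[Proof of Proposition \ref{prop:half}]
For $\omega=(\sigma_1,\dots,\sigma_{2k})$ let $Z_\omega=\sum_iL(\sigma_i)$. Put
$p=\lceil\lambda^{-k/2}\rceil$ and $h=1/(2p)$. By Lemma \ref{lem:rho}(3),
$d_{1/4}(Z_\omega)-d_{3/4}(Z_\omega)\lesssim r$. So for one of the numbers
$\theta=\frac14+jh$ with $0\le j<p$,
\begin{equation}\label{eq:gap}
\EE_\omega\bigl[d_\theta(Z_\omega)-d_{\theta+h}(Z_\omega)\bigr]
\lesssim\lambda^{k/2}r .
\end{equation}
The left side is a constant, so $\theta$ does not depend on $b$. Fix this
$\theta$, and write $\rho$ and $U$ for $\rho_\theta$ and $U_\theta$.

\emph{Step 1: two samples span almost the same space.} Let
$f(m)=\EE\,\rho(L(\sigma_1)+\dots+L(\sigma_m))$. Consider $4k$ columns, and call
the first $k$ and the last $k$ of them \emph{outer}. For a middle index $j$, the
subspace
\[
\sum_{i\le k}L_2(\sigma_i,\sigma_j)+\sum_{i>3k}L_1(\sigma_j,\sigma_i)
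\subseteq L(\sigma_j)
\]
has mean codimension $\lesssim\lambda^kr$, by Lemma \ref{lem:core}. It lies in
the sum of the outer columns and of the spaces $\Delta(\sigma_i,\sigma_j)$ for
$i\le k$ and $\Delta(\sigma_j,\sigma_i)$ for $i>3k$.

Now $\rho$ is monotone, subadditive and at most $\min(s,\dim)$, and the mean of
$\rho$ on the sum of the outer columns is $f(2k)$. With Lemma \ref{lem:size}(1)
we obtain
\[
f(4k)-f(2k)\lesssim\lambda^kr .
\]
By monotonicity and submodularity,
$D(Z,Z')=2\rho(Z+Z')-\rho(Z)-\rho(Z')$ is a pseudometric. The invariant function
$a(\omega)=\EE_{\omega'}D(Z_\omega,Z_{\omega'})$ satisfies
\begin{equation}\label{eq:a}
\EE_\omega\,a(\omega)=2f(4k)-2f(2k)\lesssim\lambda^kr .
\end{equation}

\emph{Step 2: good samples.} Call $\omega$ \emph{good} if each of
\[
a(\omega),\qquad d_\theta(Z_\omega)-d_{\theta+h}(Z_\omega),\qquad
\dim H(\sigma_1)/L(\sigma_1)
\]
is at most four times the bound on its mean in \eqref{eq:a}, \eqref{eq:gap} and
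Lemma \ref{lem:core}, respectively. Goodness is invariant, and good samples exist
by Markov's inequality.

Let $\omega_1,\omega_2,\omega_3$ be good over the same $b$, and write
$Z_i=Z_{\omega_i}$. Then $D(Z_i,Z_j)\le a(\omega_i)+a(\omega_j)$. By
submodularity,
\[
\rho(Z_1+Z_2+Z_3)-\rho(Z_i)\lesssim\lambda^kr .
\]
By Lemma \ref{lem:rho}(2), there is a constant $\kappa\lesssim\lambda^{k/2}r$
that bounds the dimensions of the kernels and cokernels of all the natural maps
\[
U(Z_i)\to U(Z_i+Z_j),\qquad U(Z_i)\to U(Z_1+Z_2+Z_3).
\]

Call a linear map $t_{ji}:U(Z_i)\to U(Z_j)$ \emph{admissible} if it commutes with
the natural maps into $U(Z_i+Z_j)$ up to rank $\kappa$. Admissible maps exist by
the bound on the cokernel, and their translates by $\Gamma$ are admissible. For
any admissible maps,
\begin{equation}\label{eq:comp}
\rank(t_{32}t_{21}-t_{31})\le4\kappa .
\end{equation}
Indeed, the rank is at most $3\kappa$ after composing with
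$U(Z_3)\to U(Z_1+Z_2+Z_3)$, and this map has kernel of dimension at most
$\kappa$.

\emph{Step 3: the new cocycle.} Choose a good $\omega(b)$ for each $b$, and put
$V'(b)=U(Z_{\omega(b)})$. Let $\ph'(\gamma,b)$ be the composition
\[
U(Z_{\omega(b)})\xrightarrow{\ \gamma\ }U(Z_{\gamma\omega(b)})
\xrightarrow{\ t\ }U(Z_{\omega(\gamma b)}),
\]
where $t$ is admissible over $\gamma b$, and $t=1$ if $\gamma=e$. By
\eqref{eq:comp}, $\ph'$ is a $4\kappa$-cocycle.

Put $\xi'_b=\xi_{Z_{\omega(b)}}$. Its kernel has dimension $\lesssim r$ by Lemma
\ref{lem:rho}(3). So does its cokernel, by the same lemma and the inequality
$\dim\xi Z_\omega\ge\dim L(\sigma_1)-2r$.

For good $Z_1,Z_2$, Lemma \ref{lem:rho}(3) shows that $\xi_{Z_i}$ agrees, up to
rank $\lesssim r$, with the natural map to $U(Z_1+Z_2)$ followed by
$\xi_{Z_1+Z_2}$. Hence $\rank(\xi_{Z_2}t_{21}-\xi_{Z_1})\lesssim r$. Together
with \eqref{eq:xi}, this gives
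\[
\rank\bigl(\xi'_{\gamma b}\ph'(\gamma,b)-\ph(\gamma,b)\xi'_b\bigr)\lesssim r .
\]

For some absolute $C$, we have thus built a $k^C\lambda^{k/2}r$-cocycle with a
$k^Cr$-comparison map to $\ph$. Fix $k$ with $k^C\lambda^{k/2}\le\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KZ}]
The rank of an operator is the supremum of the ranks of its finite-dimensional
compressions, so we may assume that $A(m)$ is a finite square matrix. Apply
Theorem \ref{thm:amenable} to
\[
\ph(m)=\begin{pmatrix}1&A(m)\\0&1\end{pmatrix}.
\]
After adding an identity block to $\ph$, we get an invertible $T$ with
$\rank(\ph(m)-T^m)=O(r)$ for all $m$. Since $(\ph(1)-1)^2=0$, the matrix
$(T-1)^2$ has rank $O(r)$. The Laurent polynomial $T^m-1-m(T-1)$ is divisible by
$(T-1)^2$. Hence $\ph(m)-1-m(\ph(1)-1)$ has rank $O(r)$, and its only nonzero
block is $A(m)-mA(1)$.
\end{proof}

\section{Semisimple Lie groups and lattices}

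Let $G$ and $\Gamma$ be as in Theorem \ref{thm:lattices}. Let
$\ph:\Gamma\to GL(V)$ be an $r$-cocycle that does not depend on $b$. Since
$\Gamma$ is countable, we may replace $F$ by the countable subfield generated by
the entries of $\ph$. In this section $C$ denotes constants that depend only on
$G$, and $X\approx Y$ means $\rank(X-Y)\le Cr$ almost everywhere.

Fix an Iwasawa decomposition $G=KAN$, and let $Z$ be the centralizer of $A$. Each
Weyl chamber $c$ determines a unipotent subgroup $N_c$ and a minimal parabolic
subgroup $P_c=ZN_c$. Both $Z$ and $P_c$ are amenable.

By Moore's theorem \cite[2.2.6]{Zim}, every closed noncompact subgroup of $G$
acts ergodically on the probability space $\Gamma\backslash G$. Consequently
$\Gamma$ acts ergodically on $G/Z$ and on $G/P_c$, and Section \ref{sec:means}
applies to these actions.

We call a cocycle over $G/H$ a \emph{bundle over $G/H$}. We pull it back to $G$,
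and write $E_g$ for its fibers and $\gamma:E_g\to E_{\gamma g}$ for the action.
Subbundles and maps of bundles are measurable and $\Gamma$-equivariant.

We use the Mautner phenomenon in the following form:
\begin{quote}
$(*)$ Let $m$ be a real function on $N_c\cap N_{c'}$ that is invariant under
conjugation by $A$ and tends to $0$ at $e$. Then $m=0$.
\end{quote}
This holds because some element of $A$ contracts $N_c$ to $e$.

\subsection{One bundle for all chambers}

\begin{lem}\label{lem:bundle}
There is a bundle $E$ over $G/Z$, with a $Cr$-comparison map $\xi$ to $\ph$, that
has the following property. For each chamber $c$ there are a bundle $E^c$ over
$G/P_c$, a comparison map $\xi^c$ from $E^c$ to $\ph$ defined over $G/P_c$, and
an isomorphism $j_c:E\to E^c$ over $G/Z$ with $\xi^cj_c\approx\xi$.
\end{lem}

\begin{proof}
Theorem \ref{thm:cocycle} gives bundles $U^c$ over $G/P_c$ with
$C_0r$-comparison maps $\eta^c$ to $\ph$. Over $G/Z$, put
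\[
D_g=\Bigl\{(u_c)\in\bigoplus_cU^c_g:\ \eta^c_gu_c
\text{ does not depend on }c\Bigr\}.
\]
The projections $D_g\to U^c_g$ have kernel and cokernel of dimension at most
$Cr$, and $\dist(\gamma D_g,D_{\gamma g})\le Cr$.

Using the mean for $B=G/Z$, let $\bar D_g$ be the largest minimizer of
\[
W\mapsto\EE_x\dist(W,\,xD_{x^{-1}g}).
\]
By uniqueness, $\bar D$ is a subbundle. The function above is at most $Cr$ at
$D_g$, and hence also at $\bar D_g$. The triangle inequality gives
$\dist(\bar D_g,D_g)\le Cr$. So the projections $p_c:\bar D\to U^c$ have kernel
and cokernel of dimension at most $Cr$, and $\eta^cp_c\approx\eta^{c'}p_{c'}$.

Put $D^0=\sum_c\ker p_c$ and $E=\bar D/D^0$. Then $p_c$ induces an isomorphism
\[
j_c:E\to E^c:=p_c\bar D/p_cD^0 .
\]

We claim that every subbundle $I\subseteq U^c$ over $G/Z$ is defined over
$G/P_c$. For $u\in N_c$ we have $U^c_{gu}=U^c_g$, and the set
$\{g:I_{gu}\ne I_g\}$ is $\Gamma$-invariant. Let $m(u)$ be its measure in
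$\Gamma\backslash G$. As $I$ is right $A$-invariant, $m$ is invariant under
conjugation by $A$. As translation is continuous in measure, $m(u)\to0$ when
$u\to e$. So $m=0$ by $(*)$, which proves the claim.

Thus $E^c$ is a bundle over $G/P_c$. Let $\xi^c$ be a linear section
$E^c\to p_c\bar D$, chosen measurably over $G/P_c$, followed by $\eta^c$. Since
$\dim D^0\le Cr$, this is a $Cr$-comparison map, and
$\xi^cj_c\approx\xi^{c'}j_{c'}$. Take $\xi=\xi^cj_c$ for any one $c$.
\end{proof}

By ergodicity $\dim E_g$ is constant, and we identify all the fibers with one
space, measurably over $G/Z$. A \emph{lift} of $h\in G$ is a pair $(h,\tau)$,
where $\tau(g):E_{gh}\to E_g$ is a measurable $\Gamma$-equivariant family of
isomorphisms, taken modulo null sets. Lifts form a group $\Lambda$ under
\[
(h,\tau)(h',\tau')=\bigl(hh',\ g\mapsto\tau(g)\tau'(gh)\bigr).
\]
It is a topological group for convergence of $h$ together with local convergence
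in measure of $\tau$, where $F$ is discrete. The length
\[
\|(h,\tau)\|=\operatorname*{ess\,sup}_g\ \rank\bigl(\xi_g\tau(g)-\xi_{gh}\bigr)
\]
is subadditive on $\Lambda$.

For a lift $\kappa=(e,\tau)$ of the identity, let $|\kappa|$ be the measure of
$\{\tau\ne1\}$ in $\Gamma\backslash G$. It is invariant under conjugation in
$\Lambda$, and it tends to $0$ as $\kappa\to1$.

The formula
\[
\pi_c(p)=\bigl(p,\ g\mapsto j_c(g)^{-1}j_c(gp)\bigr)
\]
defines a continuous homomorphism $\pi_c:P_c\to\Lambda$. Lemma \ref{lem:bundle}
gives $\|\pi_c(p)\|\le Cr$ for all $p\in P_c$. On $Z$, every $\pi_c$ equals
$z\mapsto(z,1)$. Applying $(*)$ to $m(u)=|\pi_c(u)^{-1}\pi_{c'}(u)|$ shows that
$\pi_c=\pi_{c'}$ on $N_c\cap N_{c'}$. We may therefore write $\pi$ for all of
them on $Z\cup\bigcup_cN_c$.

\subsection{Gluing in higher rank}

Every $g$ near $e$ factors uniquely as $g=n^-zn$, with $n^-\in N_{-c}$, $z\in Z$
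and $n\in N_c$ all near $e$. Put
\[
\pi^c(g)=\pi(n^-)\pi(z)\pi(n).
\]
The next lemma is the only place where the rank of $G$ is used.

\begin{lem}\label{lem:local}
The maps $\pi^c$ coincide near $e$, and they define a continuous local
homomorphism from $G$ to $\Lambda$.
\end{lem}

\begin{proof}
It suffices to compare adjacent chambers $c,c'$. Let their common wall be
$\ker\alpha$, where $\alpha$ is a root that is positive on $c$. Since the rank is
at least $2$, the group $A_\alpha=\exp(\ker\alpha)$ is noncompact.

Let $L$ be the centralizer of $A_\alpha$. Let $U^\pm$ be the unipotent subgroups
attached to the positive multiples of $\pm\alpha$, and put
$Q^\pm=N_{\pm c}\cap N_{\pm c'}$. Note that $U^+\subseteq N_c\cap N_{-c'}$ and
$U^-\subseteq N_{-c}\cap N_{c'}$.

By the inverse function theorem, each $g$ near $e$ can be written as
$g=q^-\ell q^+$ with $q^\pm\in Q^\pm$ and $\ell\in L$, and
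\[
\ell=u^-zu^+=v^+z'v^-,\qquad u^\pm,v^\pm\in U^\pm,\quad z,z'\in Z,
\]
with all factors near $e$. It follows that
\[
\pi^c(g)=\pi(q^-)\pi^c(\ell)\pi(q^+),\qquad
\pi^{c'}(g)=\pi(q^-)\pi^{c'}(\ell)\pi(q^+).
\]

Consider the lift $\kappa(\ell)=\pi^c(\ell)^{-1}\pi^{c'}(\ell)=(e,\tau)$. Each of
its six factors commutes with $\pi(A_\alpha)$, because the corresponding elements
commute inside $P_c$ or $P_{c'}$. So $\tau$ is right $A_\alpha$-invariant, and
Moore's theorem gives $|\kappa(\ell)|\in\{0,1\}$. But $|\kappa(\ell)|\to0$ as
$\ell\to e$. Hence $\kappa(\ell)=1$ for $\ell$ near $e$, and $\pi^c=\pi^{c'}$
near $e$.

Call the common map $\pi$. Since $\pi_{-c}$ is a homomorphism, the formula for
$\pi^c$ gives $\pi(pg)=\pi_{-c}(p)\pi(g)$ for $p\in P_{-c}$ and $g\in G$ near
$e$. This holds for every chamber. Applying it to the factors of $h=n^-zn$, one
at a time, gives $\pi(hg)=\pi(h)\pi(g)$ for $h,g$ near $e$.
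\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattices}]
The local homomorphism extends to a continuous homomorphism
$\tilde\pi:\tilde G\to\Lambda$ on the universal cover. It sends each element to a
lift of its image in $G$.

Fix a chamber $c$. Consider the three connected subgroups of $\tilde G$ that have
the same Lie algebras as $N_{-c}$, $Z$ and $N_c$. On each of them $\tilde\pi$ is
given by $\pi_{\pm c}$, since this is true near $e$. So $\|\tilde\pi\|\le Cr$ on
their product $\Omega$. The set $\Omega$ is a neighborhood of $e$ that does not
depend on $\ph$, and every compact subset of $\tilde G$ lies in a power of it.
Since $G=KAN$ with $K$ compact, every $h\in G$ has a preimage $\tilde h$ with
$\|\tilde\pi(\tilde h)\|\le Cr$.

The kernel of $\tilde G\to G$ is central and finitely generated. Fix generators
$z_1,\dots,z_m$, and write $\tilde\pi(z_i)=(e,\tau_i)$. We have
$\|\tilde\pi(z_i)\|\le Cr$ and $\dim\ker\xi_g\le Cr$, so $\tau_i\approx1$. The
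subbundle
\[
E'_g=\bigcap_i\ker(\tau_i(g)-1)
\]
over $G$ therefore has codimension at most $Cr$ in $E$. It is preserved by
$\tilde\pi(\tilde G)$, and on it $\tilde\pi$ factors through $G$.

We obtain isomorphisms $\tau_h(g):E'_{gh}\to E'_g$ for $h\in G$. By continuity of
$\tilde\pi$, they have a jointly measurable version. Put
$t(g,g')=\tau_{g^{-1}g'}(g)$. By Fubini's theorem, almost everywhere
\[
t(g,g')t(g',g'')=t(g,g''),\qquad
\gamma\,t(g,g')=t(\gamma g,\gamma g')\,\gamma,\qquad
\xi_g\,t(g,g')\approx\xi_{g'} ,
\]
where $\xi$ is now restricted to $E'$.

Let $W$ be the space of measurable sections $f$ of $E'$, modulo null sets, such
that $f(g)=t(g,g')f(g')$ almost everywhere. By the second relation,
$(\psi(\gamma)f)(\gamma g)=\gamma f(g)$ defines a representation $\psi$ of
$\Gamma$ on $W$. By the first relation, $w\mapsto t(\cdot,g_0)w$ is an
isomorphism $E'_{g_0}\to W$ for almost every $g_0$. So $W$ is finite-dimensional,
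and the evaluation map $\mathrm{ev}_g:W\to E'_g$ is an isomorphism for almost
every $g$.

By the third relation, $\xi_g\mathrm{ev}_g\approx\xi_{g'}\mathrm{ev}_{g'}$ for
almost every pair $(g,g')$. Fix a typical $g_1$ and put
$\zeta=\xi_{g_1}\mathrm{ev}_{g_1}$. Then for every $\gamma$ and almost every $g$,
\[
\zeta\,\psi(\gamma)\approx\xi_{\gamma g}\,\mathrm{ev}_{\gamma g}\,\psi(\gamma)
=\xi_{\gamma g}\,\gamma\,\mathrm{ev}_g
\approx\ph(\gamma)\,\xi_g\,\mathrm{ev}_g\approx\ph(\gamma)\,\zeta .
\]
Thus $\zeta$ is a $Cr$-comparison map from $\psi$ to $\ph$, and Lemma
\ref{lem:convert} completes the proof.
\end{proof}

\section{Strict stability and negatively curved groups}

\subsection{Strict stability}

We need a linear form of Wagner's theorem on almost invariant subspaces. Kazhdan
and Polishchuk \cite{KP} proved a superexponential bound and conjectured a
polynomial or linear one.

\begin{lem}\label{lem:wagner}
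Let $\Gamma$ act linearly on a finite-dimensional space, and let $D$ be a
subspace with $\dist(D,\gamma D)\le t$ for all $\gamma$. Then some invariant
subspace $W$ satisfies $\dist(W,D)\le t$.
\end{lem}

\begin{proof}
For a mean $\mu$ on $\Gamma$, not necessarily invariant, let $f_\mu(W)$ be the
$\mu$-average of $\dist(W,\gamma D)$. Let $W_\mu$ be its largest minimizer. The
function $\mu\mapsto\min f_\mu$ is an infimum of continuous affine functions, so
it attains its maximum on the compact set of means. Among the maximizing means,
choose $\mu$ with $\dim W_\mu$ least.

For $\gamma\in\Gamma$, the mean $\nu=(\mu+\gamma\mu)/2$ is also maximizing. So
each minimizer of $f_\nu$ minimizes both $f_\mu$ and $f_{\gamma\mu}$, and hence
$W_\nu\subseteq W_\mu\cap\gamma W_\mu$. By the choice of $\mu$, this forces
$\gamma W_\mu=W_\mu$. Finally, $\dist(W_\mu,D)=f_\mu(W_\mu)\le f_\mu(D)\le t$.
\end{proof}

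\begin{proof}[Proof of Theorem \ref{thm:negative}(1)]
Let $\psi$ be an irreducible representation on $U=F^{n+1}$, and let
$\xi:U\to F^n$ be the coordinate projection. As in \cite{Bac}, we compress
$\psi$: let $\ph(\gamma)$ be an invertible matrix within rank $1$ of the
$n\times n$ corner of $\psi(\gamma)$. Then $\ph$ is a $(4/n)$-representation, and
$\rank(\xi\psi(\gamma)-\ph(\gamma)\xi)\le2$.

Suppose that $\psi'$ is a representation on $F^n$ with $d(\ph,\psi')=t/n$. The
graph $D$ of $\xi$ is moved a distance at most $2t+4$ by $\psi\oplus\psi'$. By
Lemma \ref{lem:wagner}, it is within $2t+4$ of an invariant subspace $W$. As $U$
is irreducible and $\dim U>n$, either $W\supseteq U\oplus0$ or
$W\subseteq0\oplus F^n$. In both cases $\dist(W,D)\ge n$, so $t\ge n/2-2$. Hence
irreducible representations of unbounded dimension rule out strict stability.

Conversely, let $\Gamma$ be flexibly stable, with all irreducible representations
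of dimension at most $m$. Suppose that $\ph$ has dimension $n$ and is within
$\varepsilon$ of a representation of dimension $N$. Pass to a subrepresentation
of dimension between $\min(n,N)-m$ and $\min(n,N)$, and add a trivial summand to
reach dimension $n$. The result has an $O(\varepsilon n+m)$-comparison map to
$\ph$. We make this map invertible by a change of rank $O(\varepsilon n+m)$, and
conjugate by it. This gives strict distance $O(\varepsilon)$ when
$n\ge m/\varepsilon$. For smaller $n$, every $\delta$-representation with
$\delta<\varepsilon/m$ is already a representation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:negative}(2)]
The group $\operatorname{Ad}\Gamma$ is finitely generated and linear in
characteristic zero. By Platonov's theorem, it has a subgroup $\Gamma_0$ of
finite index that is residually a finite $\ell$-group, for some prime
$\ell\neq\operatorname{char}F$. By Borel density and the Tits alternative,
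$\Gamma_0$ contains a nonabelian free group.

Suppose that the irreducible representations of $\Gamma$ over $F$ have dimension
at most $m$. Inducing and restricting shows that the same holds for $\Gamma_0$.
By Maschke's theorem for the $\ell$-quotients, $F[\Gamma_0]$ embeds in a product
of copies of $M_m(F)$, and so it satisfies a polynomial identity. This is
impossible, because it contains a free algebra on two generators. Now apply part
(1).
\end{proof}

\subsection{Acylindrically hyperbolic groups}

\begin{proof}[Proof of Theorem \ref{thm:negative}(3)]
An acylindrically hyperbolic group $\Gamma$ has a hyperbolically embedded
subgroup $H=\langle a,b\rangle\times K$, where $\langle a,b\rangle$ is free of
rank $2$ and $K$ is finite \cite{DGO,Osin}. Following Rolli \cite{Rol}, define
$q:H\to\ell^1(\mathbb N)$ by ignoring $K$ and setting, on reduced words,
\[
q(a^{n_1}b^{m_1}\cdots a^{n_j}b^{m_j})
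=\sum_{m_i\ne0}\operatorname{sign}(m_i)\,e_{|m_i|}.
\]
This map is antisymmetric, and it is additive up to an error of norm at most $3$.

Hull and Osin \cite[Theorem 4.2]{HO} extend any such map to a map
$\tilde q:\Gamma\to\ell^1(\mathbb N)$ that is additive up to a bounded error. In
their construction, $\tilde q(\gamma)$ is a finite sum of averages of values of
$q$. Each average runs over the entrance--exit pairs of one coset of $H$, and by
\cite[Lemma 3.3(b)]{HO} the number of these pairs is uniformly bounded. So for
some integer $M\geq1$, the map $f=M\tilde q$ has integer coordinates $f_i$. It
follows that $f(\gamma\gamma')-f(\gamma)-f(\gamma')$ has boundedly many nonzero
coordinates.

Let $c\in GL_{M+1}(F)$ be the permutation matrix of an $(M+1)$-cycle, and put
\[
\ph_m(\gamma)=\bigoplus_{i=1}^mc^{f_i(\gamma)}\in GL_{(M+1)m}(F).
\]
This is an $O(1/m)$-representation. We have $\ph_m(a)=1$ and
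$\rank(\ph_m(b)-1)\le M$, whereas $\rank(\ph_m(w)-1)\ge m$ for
$w=abab^2\cdots ab^m$.

We conclude as in \cite[Section 4]{Bac}. If $d(\ph_m,\psi)\le\varepsilon$ for a
representation $\psi$, then $\psi(a)$ and $\psi(b)$ fix pointwise a common
subspace of codimension $O(\varepsilon m+1)$. So does $\psi(w)$. Hence
$m=O(\varepsilon m+1)$, with constants depending only on $M$. This fails when
$\varepsilon$ is small and $m$ is large.
\end{proof}

\end{document}
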